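\documentclass[a4paper,11pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=3.2cm, bottom=3.2cm, left=2.8cm,right=2.8cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Lower bounds for bodies of constant width]{Lower bounds for the volume of bodies of constant width in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a convex body of constant width in $\R^n$ has at least $2^{-1/2}(0.867)^n$ times the volume of the ball of the same width. This is an exponential improvement of Schramm's bound of 1988, whose base tends to $\sqrt3-1=0.732\ldots$. By a known example, the base cannot exceed $0.891$. Corresponding estimates follow for all the quermassintegrals.
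\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Blaschke-Lebesgue problem in high dimension, that is, the behaviour for large $n$ of
\[
r_n=\inf\left\{\left(\frac{|K|}{\omega_n}\right)^{1/n}\colon K\subset\R^n\text{ is a convex body of constant width }2\right\}.
\]
Here $|K|$ is the Lebesgue measure of $K$, $\omega_n$ is the measure of the unit ball, and constant width $2$ means that any two distinct parallel supporting hyperplanes of $K$ are at distance $2$. The unit ball is admissible, so $r_n\le1$.

In the plane the infimum is attained by the Reuleaux triangle (see \cite{leb,bla}). For lower bounds in higher dimension we refer to \cite{cha} and to the monograph \cite{mmo}. Schramm proved in \cite{sch} that
\begin{equation}\label{schramm}
r_n\ge\sqrt{3+\frac{2}{n+1}}-1,
\end{equation}
and asked whether $r_n$ stays away from $1$. Arman, Bondarenko, Nazarov, Prymak and Radchenko answered this question in \cite{abnpr}. They constructed bodies of constant width which give $r_n<0.9$ for large $n$, and whose volume radius tends to $0.8907\ldots$. Together, the two results give
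\[
0.732\ldots=\sqrt3-1\le\liminf_{n\to\infty}r_n\le\limsup_{n\to\infty}r_n\le0.891.
\]
As far as we know, the left-hand side has not been improved since \cite{sch}, and it was an open problem whether $\sqrt3-1$ is the true exponential rate.

We prove that it is not. More precisely, for every $n$ and every $K\subset\R^n$ of constant width $2$ we have
\begin{equation}\label{intromain}
|K|\ge\frac1{\sqrt2}\,(0.867)^n\,\omega_n
\end{equation}
(see Section 3 for the exact constant). The interval for the limit points of $r_n$ thus shrinks from $[0.732,0.891]$ to $[0.867,0.891]$. We do not determine the limit, and we do not prove that it exists.

As in \cite{sch}, we start from the fact that $K$ is the intersection of the balls of radius $2$ centered at its points. Hence $K$ is a level set of $\Phi(y)=\max_{x\in K}|y-x|^2$, and its volume can be recovered from the integrals of $e^{-b\Phi}$. We express these integrals through the stochastic representation of F\"ollmer, Bou\'e--Dupuis and Borell (see \cite{fol,bd,bor,leh}), in which the drift is a martingale with values in $K$. The new step is to run the process twice, with negatively correlated noises. The two drifts are at distance at most $2$, and their diffusion matrices have nonnegative scalar product. In terms of the Wiener chaos expansion these two facts are linear inequalities, and a suitable combination of them gives \eqref{intromain}.

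Section 2 collects the tools from convex geometry and stochastic calculus. The main result is stated and proved in Section 3. In Section 4 we pass from the volume to the other quermassintegrals.

\section{Notation and preliminaries}
In what follows $n\ge2$, and
\begin{equation}\label{ipo}
K\subset\R^n\text{ is a convex body of constant width }2.
\end{equation}
For $n\times n$ matrices we write $\langle M,N\rangle=\tr(MN^T)$ and $|M|^2=\langle M,M\rangle$. We also set $a_+=\max\{a,0\}$.

\subsection{Constant width and quermassintegrals}
We refer to \cite{mmo,schn} for the contents of this subsection. If $h_K$ is the support function of $K$, then \eqref{ipo} means that $h_K(\xi)+h_K(-\xi)=2$ for all unit vectors $\xi$. In particular, $K$ has diameter $2$. The function
\[
\Phi(y)=\max_{x\in K}|y-x|^2,\qquad y\in\R^n,
\]
is convex and coercive, and
\begin{equation}\label{level}
K=\{\Phi\le4\}.
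\end{equation}
Indeed, let $\Phi(y)\le4$, and let $\xi$ be a unit vector. Choosing $x\in K$ with $-x\cdot\xi=h_K(-\xi)$, we find $y\cdot\xi\le2+x\cdot\xi=h_K(\xi)$, so that $y\in K$. The other inclusion follows from the value of the diameter. Moreover, $\Phi<4$ in the interior of $K$.

By the Brunn-Minkowski inequality and the convexity of $\Phi$, the function
\begin{equation}\label{bm}
f(s)=|\{\Phi\le s\}|^{1/n}
\end{equation}
is concave on $[\min\Phi,+\infty)$.

The quermassintegrals $W_i(K)$ are defined by $|K+tB_1|=\sum_{i=0}^n\binom ni W_i(K)t^i$, $t>0$, where $B_1$ is the unit ball. They all equal $\omega_n$ if $K=B_1$, and $nW_1(K)$ is the perimeter of $K$. The Aleksandrov-Fenchel inequalities give
\begin{equation}\label{af}
\left(\frac{W_i(K)}{\omega_n}\right)^{\frac1{n-i}}\ge\left(\frac{|K|}{\omega_n}\right)^{\frac1n},\qquad1\le i\le n-1.
\end{equation}

\subsection{Correlated Brownian motions}
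Let $X=(X_t)_{0\le t\le1}$ and $\tilde X$ be independent standard Brownian motions in $\R^n$. For $\theta\in[-1,1]$ the process
\[
X^\theta=\theta X+\sqrt{1-\theta^2}\,\tilde X
\]
is again a standard Brownian motion. Given a functional $F=F(X)$, we write $F^\theta=F(X^\theta)$.

Suppose that $F$ is square integrable, with values in a Euclidean space, and let $F=\sum_{j\ge0}F_j$ be its Wiener chaos expansion, so that $F_0=\E F$. Mehler's formula (see \cite[Section 1.4]{nua}) states that
\begin{equation}\label{mehler}
\E\langle F,F^\theta\rangle=\sum_{j=0}^\infty\theta^j\,\E|F_j|^2,\qquad-1\le\theta\le1.
\end{equation}
The case $\theta<0$ reduces to the case $\theta>0$, since $F_j(-X)=(-1)^jF_j(X)$.

\subsection{The F\"ollmer process}\label{secfol}
The following construction is classical (see \cite{fol,bor,leh}). We include the computations that we need.

Let $\sigma>0$, and let $g\colon\R^n\to\R$ be a smooth convex function whose derivatives of each order $\ge1$ are bounded. We define
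\begin{equation}\label{defu}
u(t,y)=-\sigma^2\log\E\exp\left(-\frac{g(y+\sigma X_{1-t})}{\sigma^2}\right),\qquad0\le t\le1,\ y\in\R^n.
\end{equation}
Each derivative of $e^{-g/\sigma^2}$ is bounded by a multiple of $e^{-g/\sigma^2}$. Hence the derivatives of $u$ in $y$ of each order $\ge1$ are bounded on $[0,1]\times\R^n$. The heat equation gives
\begin{equation}\label{hj}
\partial_tu+\frac{\sigma^2}2\Delta u-\frac12|Du|^2=0,\qquad u(1,\cdot)=g.
\end{equation}
By Pr\'ekopa's theorem \cite{pre}, the convolution of two log-concave functions is log-concave. Therefore $u(t,\cdot)$ is convex for every $t$.

Since $Du$ is Lipschitz in $y$, for each path of $X$ there is a unique solution $Y$ of
\begin{equation}\label{sde}
Y_t=\sigma X_t+\int_0^tZ_s\,ds,\qquad Z_t=-Du(t,Y_t).
\end{equation}
We put
\[
S_t=\sigma D^2u(t,Y_t).
\]
The process $S$ is bounded, continuous and adapted, and its values are symmetric positive semidefinite matrices. Applying It\^o's formula to $Du(t,Y_t)$ and using the gradient of \eqref{hj}, we see that the drift terms cancel. Thus
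\begin{equation}\label{mart}
Z_t=Z_0-\int_0^tS_s\,dX_s,
\end{equation}
where $Z_0$ is deterministic. In the same way, the drift of $u(t,Y_t)$ is $-\frac12|Z_t|^2$, so that
\begin{equation}\label{value}
2u(0,0)=2\,\E g(Y_1)+\int_0^1\E|Z_t|^2\,dt.
\end{equation}

Finally, we introduce
\begin{equation}\label{defA}
A_t(\theta)=\E\langle S_t,S_t^\theta\rangle=\sum_{j=0}^\infty a_j(t)\,\theta^j,\qquad-1\le\theta\le1.
\end{equation}
The expansion is \eqref{mehler} for $F=S_t$. In particular,
\begin{equation}\label{coeff}
a_j(t)\ge0,\qquad A_t(1)=\E|S_t|^2,\qquad a_0(t)=|\E S_t|^2\ge\frac1n(\E\tr S_t)^2.
\end{equation}
Two positive semidefinite matrices have nonnegative scalar product. Hence
\begin{equation}\label{pos}
A_t(\theta)\ge0\qquad\text{for all }\theta\in[-1,1].
\end{equation}

\section{The case of the volume}
Our main result is the following.

\begin{theo}\label{main}
Let $K$ be as in \eqref{ipo}. Then
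\begin{equation}\label{tesi}
|K|\ge\frac1{\sqrt2}\,\rho^n\,\omega_n,\qquad\text{where}\quad\rho^2=\frac{224}{205}\left(\frac{1052}{2261}\right)^{19/39},\quad\rho=0.8675\ldots.
\end{equation}
In particular, $\liminf_{n\to\infty}r_n\ge\rho>\sqrt3/2$.
\end{theo}

\begin{rem}
For $n=6$ the estimates \eqref{schramm} and \eqref{tesi} give, respectively, the lower bounds $0.288\ldots$ and $0.301\ldots$ for $|K|/\omega_n$. The right-hand side of \eqref{schramm} decreases with $n$, and is smaller than $\rho$ for $n\ge6$. Hence \eqref{tesi} is the stronger estimate for all $n\ge6$.
\end{rem}

The proof rests on four lemmas. Before stating them, we choose the function $g$ of Section \ref{secfol}. Let
\[
G(y)=\max_{x\in K}\left(\frac{|x|^2}2-x\cdot y\right),\qquad\text{so that}\quad\Phi(y)=|y|^2+2G(y).
\]
The function $G$ is convex and Lipschitz, with constant $R=\max_{x\in K}|x|$. At every point $y$ where $G$ is differentiable, the maximum is attained at the single point $x(y)=-DG(y)\in K$.

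We fix $\eps>0$ and a smooth even probability density $\eta$ supported in $\{|\xi|\le\eps\}$, and we set
\[
g=G*\eta,\qquad z(y)=\int x(y+\xi)\,\eta(\xi)\,d\xi,\qquad c(y)=\int|x(y+\xi)|^2\,\eta(\xi)\,d\xi.
\]
Then $g$ satisfies the assumptions of Section \ref{secfol}, and $Dg=-z$. Jensen's inequality gives
\begin{equation}\label{jensen}
g\ge G,\qquad c\ge|z|^2.
\end{equation}
Averaging the identity $2G(y+\xi)=|x(y+\xi)|^2-2x(y+\xi)\cdot(y+\xi)$, we obtain
\begin{equation}\label{gup}
2g(y)\le c(y)-2z(y)\cdot y+2\eps R.
\end{equation}
Averaging the inequality $|x(y+\xi)-x(y'+\xi')|^2\le4$ with respect to $\xi$ and $\xi'$, we obtain
\begin{equation}\label{diam}
c(y)+c(y')-2z(y)\cdot z(y')\le4\qquad\text{for all }y,y'\in\R^n.
\end{equation}

From now on $u$, $Y$, $Z$ and $S$ are associated with this $g$ and with an arbitrary $\sigma>0$. We have $Z_1=z(Y_1)$, and so, by \eqref{jensen},
\[
\delta:=\E\,c(Y_1)-\E|Z_1|^2\ge0.
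\]
The first lemma translates \eqref{gup} and \eqref{diam} in terms of the functions $A_t$.

\begin{lemma}\label{lemma1}
With the above notation,
\begin{equation}\label{obj}
2u(0,0)\le\delta+\int_0^1\Big(tA_t(1)+2\sigma\sqrt{n\,a_0(t)}\Big)dt+2\eps R.
\end{equation}
Moreover, for every $q\in[0,1]$,
\begin{equation}\label{con}
\delta+\int_0^1\big(A_t(1)+qA_t(-q)\big)dt\le2.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{mart} and It\^o's isometry, $\E|Z_t|^2=|Z_0|^2+\int_0^tA_s(1)\,ds$. It follows that
\begin{equation}\label{iso}
\E\,c(Y_1)=\delta+|Z_0|^2+\int_0^1A_t(1)\,dt,\qquad\int_0^1\E|Z_t|^2dt=|Z_0|^2+\int_0^1(1-t)A_t(1)\,dt.
\end{equation}
Since $Z$ is a martingale, $\E(Z_1\cdot Z_t)=\E|Z_t|^2$. By \eqref{mart} we also have $\E(Z_1\cdot X_1)=-\int_0^1\E\tr S_t\,dt$. Thus \eqref{sde} gives
\[
\E(Z_1\cdot Y_1)=\int_0^1\E|Z_t|^2dt-\sigma\int_0^1\E\tr S_t\,dt.
\]
We insert \eqref{gup} in \eqref{value} and use this identity, getting
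\[
2u(0,0)\le\E\,c(Y_1)-\int_0^1\E|Z_t|^2dt+2\sigma\int_0^1\E\tr S_t\,dt+2\eps R.
\]
Now \eqref{obj} follows from \eqref{iso} and \eqref{coeff}.

To prove \eqref{con}, let $\theta=-q$, and consider the processes $Y^\theta$, $Z^\theta$, $S^\theta$ driven by $X^\theta$. In the filtration generated by $X$ and $\tilde X$, both $X$ and $X^\theta$ are Brownian motions, and their covariation matrix at time $t$ is $\theta t$ times the identity. Hence \eqref{mart}, written for $Z$ and for $Z^\theta$, gives
\[
\E(Z_1\cdot Z_1^\theta)=|Z_0|^2+\theta\int_0^1\E\langle S_t,S_t^\theta\rangle\,dt=|Z_0|^2-q\int_0^1A_t(-q)\,dt.
\]
The variables $Y_1$ and $Y_1^\theta$ have the same law. Taking the expectation in \eqref{diam} with $y=Y_1$ and $y'=Y_1^\theta$, we find
\[
\E\,c(Y_1)-\E(Z_1\cdot Z_1^\theta)\le2.
\]
By the first identity in \eqref{iso}, this is \eqref{con}.
\end{proof}

The second lemma is an elementary inequality for power series, and it is here that \eqref{pos} is used. We fix
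\begin{equation}\label{param}
q=\frac7{10},\qquad p=\frac{19}{20},\qquad\lambda=\frac{50}{41},
\end{equation}
and for $0\le\tau\le1/\lambda=0.82$ we define
\[
\mu(\tau)=\frac{(\tau-1+q^2)_+}p,\qquad d(\tau)=1+q-\tau-\mu(\tau).
\]
The function $d$ is decreasing, and $d(1/\lambda)=263/475>0$.

\begin{lemma}\label{lemma2}
Let $A(\theta)=\sum_{j\ge0}a_j\theta^j$, where $a_j\ge0$ and $\sum_ja_j<+\infty$. If $A(-p)\ge0$, then
\begin{equation}\label{series}
(1-\tau)A(1)+qA(-q)\ge d(\tau)\,a_0\qquad\text{for }0\le\tau\le1/\lambda.
\end{equation}
\end{lemma}

\begin{proof}
Put $s=1-\tau\in[0.18,1]$ and $\mu=\mu(\tau)\ge0$. The left-hand side of \eqref{series} is at least
\[
sA(1)+qA(-q)-\mu A(-p)=\sum_{j=0}^\infty L_ja_j,\qquad L_j=s+(-1)^j\big(q^{j+1}-\mu p^j\big).
\]
Since $L_0=d(\tau)$, it is enough to check that $L_j\ge0$ for $j\ge1$.

If $s\ge q^2$, then $\mu=0$ and $L_j\ge s-q^2\ge0$. So we may assume that $s<q^2$, in which case $\mu p=q^2-s$.

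If $j$ is odd, then, since $q\le p\le1$,
\[
L_j=s-q^{j+1}+(q^2-s)p^{j-1}=s\,(1-p^{j-1})+q^2\,(p^{j-1}-q^{j-1})\ge0.
\]

If $j\ge2$ is even, then $L_j=s+q^{j+1}-(q^2-s)p^{j-1}$ increases with $s$. Taking $s=0.18$, we are left with
\[
0.18+0.7^{\,j+1}\ge0.31\cdot0.95^{\,j-1}.
\]
For $j\ge12$ the right-hand side is at most $0.31\cdot0.95^{11}<0.177$. The other cases are listed below, with the first row rounded down and the second one rounded up:
\[
\begin{array}{c|ccccc}
j&2&4&6&8&10\\ \hline
0.18+0.7^{\,j+1}&0.523&0.348&0.262&0.220&0.199\\
0.31\cdot0.95^{\,j-1}&0.295&0.266&0.240&0.217&0.196
\end{array}
\]
The lemma is proved.
\end{proof}

Combining the two lemmas, we can estimate the integrals of $e^{-b\Phi}$ from below. Let
\[
I=\int_0^{1/\lambda}\frac{d\tau}{d(\tau)}.
\]

\begin{lemma}\label{lemma3}
For every $b>0$,
\begin{equation}\label{gauss}
\int_{\R^n}e^{-b\Phi(y)}\,dy\ge\left(\frac\pi b\right)^{n/2}e^{-2\lambda b-nI/2}.
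\end{equation}
\end{lemma}

\begin{proof}
We choose $\sigma^2=1/(2b)$. By \eqref{coeff} and \eqref{pos}, Lemma \ref{lemma2} applies to $A_t$ for each $t\in[0,1]$. With $\tau=t/\lambda$ it gives
\[
tA_t(1)+\lambda\,d(t/\lambda)\,a_0(t)\le\lambda\big(A_t(1)+qA_t(-q)\big).
\]
On the other hand,
\[
2\sigma\sqrt{n\,a_0(t)}\le\lambda\,d(t/\lambda)\,a_0(t)+\frac{n\sigma^2}{\lambda\,d(t/\lambda)}.
\]
We add these two inequalities, integrate in $t$ and use \eqref{obj}. Since $\delta\ge0$ and $\lambda\ge1$, the constraint \eqref{con} yields
\begin{equation}\label{ubound}
\begin{split}
2u(0,0)&\le\delta+\lambda\int_0^1\big(A_t(1)+qA_t(-q)\big)dt+n\sigma^2I+2\eps R\\
&\le2\lambda+n\sigma^2I+2\eps R.
\end{split}
\end{equation}
Recalling that $\Phi=|y|^2+2G$ and $G\le g$, from \eqref{defu} we get
\[
\int_{\R^n}e^{-b\Phi}\,dy=(2\pi\sigma^2)^{n/2}\,\E\exp\left(-\frac{G(\sigma X_1)}{\sigma^2}\right)\ge\left(\frac\pi b\right)^{n/2}e^{-2b\,u(0,0)}.
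\]
To conclude, we apply \eqref{ubound} and let $\eps\to0$.
\end{proof}

The last lemma is a standard consequence of the Brunn-Minkowski inequality. It says that, for a suitable $b$, the same integral is controlled from above by the volume of $K$.

\begin{lemma}\label{lemma4}
There exists $b>0$ such that
\begin{equation}\label{lap}
\int_{\R^n}e^{-b\Phi(y)}\,dy\le\frac{n!\,e^n}{n^n}\,e^{-4b}\,|K|.
\end{equation}
\end{lemma}

\begin{proof}
The function $f$ in \eqref{bm} is concave and tends to $+\infty$. Moreover, $4>\min\Phi$, and $f(4)^n=|K|$ by \eqref{level}. Hence there is $k>0$ such that
\[
f(s)\le f(4)\big(1+k(s-4)\big)\qquad\text{for all }s\ge\min\Phi.
\]
Let $b=nk$. By the layer cake formula and the change of variable $w=1+k(s-4)$,
\[
\int_{\R^n}e^{-b\Phi}\,dy=b\int_{\min\Phi}^{+\infty}e^{-bs}f(s)^n\,ds\le|K|\,e^{n-4b}\int_0^{+\infty}n\,w^ne^{-nw}\,dw.
\]
The last integral equals $n!/n^n$.
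\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
Let $b$ be given by Lemma \ref{lemma4}. From \eqref{gauss} and \eqref{lap} we have
\[
|K|\ge\frac{n^n}{n!\,e^n}\left(\frac\pi b\right)^{n/2}e^{(4-2\lambda)b}\,e^{-nI/2}.
\]
We use the inequality $e^v\ge(2ev/n)^{n/2}$, valid for $v>0$, with $v=(4-2\lambda)b$. The dependence on $b$ disappears, and
\begin{equation}\label{almost}
|K|\ge\frac{n^n}{n!\,e^n}\left(\frac{2\pi e}n\right)^{n/2}\Big[(4-2\lambda)\,e^{-I}\Big]^{n/2}.
\end{equation}

Let us compute the quantity in square brackets. The function $d$ is affine on $[0,1-q^2]$, with slope $-1$, and on $[1-q^2,1/\lambda]$, with slope $-(1+1/p)=-39/19$. Its values at $0$, $1-q^2$ and $1/\lambda$ are $17/10$, $119/100$ and $263/475$. Therefore
\[
I=\log\frac{10}7+\frac{19}{39}\log\frac{2261}{1052}.
\]
Since $4-2\lambda=64/41$, we find
\[
(4-2\lambda)\,e^{-I}=\frac{224}{205}\left(\frac{1052}{2261}\right)^{19/39}=\rho^2=0.7526\ldots.
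\]

Finally, Stirling's formula reads $\Gamma(v+1)=\sqrt{2\pi v}\,(v/e)^ve^{\beta(v)}$, where Binet's function $\beta$ is decreasing on $(0,+\infty)$. Being $\omega_n=\pi^{n/2}/\Gamma(\frac n2+1)$, it gives
\[
\frac{n^n}{n!\,e^n}\left(\frac{2\pi e}n\right)^{n/2}=\frac{\omega_n}{\sqrt2}\,e^{\beta(n/2)-\beta(n)}\ge\frac{\omega_n}{\sqrt2}.
\]
Together with \eqref{almost}, this proves \eqref{tesi}.
\end{proof}

\begin{rem}
The diameter constraint \eqref{con} alone already improves the base in \eqref{schramm}. Indeed, take $\mu=0$ and $\lambda=1/(1-q^2)$. Then \eqref{series} holds without the assumption $A(-p)\ge0$, and the same proof works with $\rho^2$ replaced by $q\,(4-2\lambda)$. For $q=0.47$ this gives the base $0.820\ldots$. The further gain comes from \eqref{pos}. The choice \eqref{param} is made to keep Lemma \ref{lemma2} easy to check, and we do not claim that it is the best possible.
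\end{rem}

\section{The case of the quermassintegrals $W_i$, $1\le i\le n-1$}
All bodies of constant width $2$ have the same mean width, that is, $W_{n-1}(K)=\omega_n$. Every quermassintegral satisfies the following bound, with a base that does not depend on $i$ or $n$.

\begin{theo}\label{main2}
Let $K$ be as in \eqref{ipo}, and let $\rho$ be as in \eqref{tesi}. Then, for $1\le i\le n-1$,
\[
W_i(K)\ge2^{-\frac{n-i}{2n}}\,\rho^{\,n-i}\,W_i(B_1).
\]
In particular, the perimeter of $K$ is at least $2^{-1/2}\rho^{\,n-1}$ times the perimeter of the unit ball.
\end{theo}

\begin{proof}
By \eqref{af} and Theorem \ref{main},
\[
\frac{W_i(K)}{\omega_n}\ge\left(\frac{|K|}{\omega_n}\right)^{\frac{n-i}n}\ge\big(2^{-1/2}\rho^n\big)^{\frac{n-i}n}.
\]
The statement on the perimeter follows from the case $i=1$.
\end{proof}

\begin{rem}
By scaling, Theorems \ref{main} and \ref{main2} hold for bodies of any constant width, provided that the unit ball is replaced by the ball of that width.
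\end{rem}

\end{document}
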